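\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\LT}{\mathbf{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Oi}{\Omega^{\infty}}
\newcommand{\Si}{\Sigma^{\infty}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\colim}{colim}

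\title{Uniqueness of infinite loop structures for finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the zeroth space of a simply connected finite spectrum has, after completion at any prime, exactly one infinite loop structure up to equivalence, and that all of its retracts come from wedge summands of the spectrum. Thus a finite, simply connected $K$-theory spectrum of a connected symmetric monoidal category or bicategory is determined at each prime by the underlying category or bicategory. The main step replaces an arbitrary map of spaces, from an infinite loop space to the zeroth space of a finite spectrum, by a map of spectra with the same effect on the Morava $K$-theory of the telescopic functors of heights at least two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A symmetric monoidal structure on a category provides the group completion of its classifying space with an infinite sequence of deloopings, and these form the $K$-theory spectrum \cite{May72,Seg74}. By theorems of Thomason \cite{Tho95} and Mandell \cite{Man10}, every connective spectrum arises in this way. Gurski, Johnson, and Osorno \cite{GJO17} proved that symmetric monoidal bicategories model the same homotopy theory. One of their reasons for moving up a dimension is that the Postnikov invariants of a spectrum should be legible in the coherence data of the symmetry.

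Behind that program is a basic question: how much does the symmetric monoidal structure add to the underlying category? Equivalently, when does the space $\Oi X$ have an infinite loop structure other than the one given by $X$? Typically it has many. The groupoid underlying a Picard groupoid records $\pi_0$ and $\pi_1$ but not the $k$-invariant, and the sum and product of finite sets lead to different deloopings of a component of $QS^0$.

Uniqueness has been known in special cases. Adams and Priddy \cite{AP76} proved it for $BSO$ and $BSU$ at each prime, and Bousfield \cite{Bou87} extended their theorem to other spaces built from topological $K$-theory. The functors of Bousfield and Kuhn \cite{Kuh89,Bou01} show that $\Oi X$ always determines each telescopic localization $L_{T(t)}X$ with $t\ge1$. They do not determine how these localizations are glued together, and they cannot see any bounded range of homotopy groups. In another direction, Campbell, Cohen, Peterson, and Selick \cite{CCPS86} studied when $QW$ is atomic. Their results apply to spheres and certain other finite complexes $W$, and for those $W$ atomicity implies uniqueness at the prime in question.

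Our main result proves uniqueness for all simply connected finite spectra.

\begin{thm}\label{thm:main}
Let $p$ be a prime and let $X$ be the $p$-completion of a simply connected finite spectrum.
\begin{enumerate}
\item If $E$ is a connective spectrum and the spaces $\Oi E$ and $\Oi X$ are homotopy equivalent, then the spectra $E$ and $X$ are equivalent.
\item Every homotopy retract of the space $\Oi X$ is equivalent to $\Oi X'$ for a wedge summand $X'$ of $X$.
\end{enumerate}
\end{thm}

The spectrum $E$ is not assumed to be finite, the spectrum $X$ is not assumed to be a suspension spectrum, and the equivalence of spaces is not assumed to be an $H$-map. Neither finiteness nor simple connectivity of $X$ can be omitted (see Section~\ref{sec:sharp}). Without completion we obtain the following.

\begin{thm}\label{thm:integral}
Let $X$ be a simply connected finite spectrum, and let $E$ be a connective spectrum with $\Oi E\simeq\Oi X$. Then $E$ is finite and $E_{(p)}\simeq X_{(p)}$ for every prime $p$. Moreover $E\simeq X$ if $X$ is rationally trivial, or if $X=\Si\Sigma W$ for a connected finite complex $W$.
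\end{thm}

We do not know whether $E\simeq X$ holds integrally in the remaining cases. For the models of \cite{GJO17}, Theorem~\ref{thm:integral} says that the stable Postnikov invariants of a simply connected finite spectrum are forced, at each prime, by the underlying bicategory (Corollary~\ref{cor:bicat}).

The difficulty in Theorem~\ref{thm:main} is to find any useful map of spectra between $E$ and $X$. The next result provides one. Here $\Phi_v$ is the telescopic functor of a $v_t$-self map $v$, which we recall in Section~\ref{sec:tel}.

\begin{thm}\label{thm:lin}
Let $X$ be the $p$-completion of a finite spectrum, let $E$ be a connective spectrum whose mod $p$ homology is finite in each degree, and let $\varphi\colon\Oi E\to\Oi X$ be a pointed map of spaces. There is a map of spectra $\ell\colon E\to X$ such that, for every $t\ge2$ and every periodic complex $(V,v)$ of height $t$,
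\[
K(t)_*\Phi_v(\Oi\ell)=K(t)_*\Phi_v(\varphi).
\]
\end{thm}

We call $\ell$ a \emph{linearization} of $\varphi$. It is a limit of operations that transfer a class to the classifying space of a finite abelian $p$-group $C$, apply $\varphi$, and then count free $C$-orbits by means of the Segal conjecture. The restriction on $t$ appears because an orbit with stabilizer $H$ has weight $|H|^{t-1}$ at height $t$. For $t\ge2$, only the free orbits contribute modulo $p$.

The weights $|H|^{t-1}$ come from the character theory of Hopkins, Kuhn, and Ravenel \cite{HKR00} and the duality of Strickland \cite{Str00}; they are the cardinalities of $BH$ in the sense of \cite{CSY21}. The use of a telescopic functor to compare two deloopings at a single height goes back to \cite{Bou87}, and it underlies Rezk's logarithm \cite{Rez06}. Theorem~\ref{thm:lin} differs in that it gives one unlocalized map for all heights at least two.

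\subsection*{Outline}

Section~\ref{sec:prelim} recalls telescopic functors and records two consequences of the nilpotence theorem.

Section~\ref{sec:segal} concerns the stable cohomotopy of finite abelian $p$-groups. We define the free orbit count, show that Morava $K$-theory computes it as evaluation on a homology class, and describe its interaction with the action of a torus.

In Section~\ref{sec:lin} we prove Theorem~\ref{thm:lin}. The torus moves the problem into the stable range, where a map of spaces is automatically a map of spectra.

Section~\ref{sec:retracts} is independent of Section~\ref{sec:lin}. We show that, for simply connected $X$, every noncontractible retract of $\Oi X$ has periodic homotopy at some height at least two. This gives a Whitehead theorem that ignores heights zero and one.

In Section~\ref{sec:unique} we combine these results to prove Theorems~\ref{thm:main} and~\ref{thm:integral}, and we give applications and examples. Appendix~\ref{app} lists the main constructions and where each hypothesis is used.

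\section{Preliminaries}\label{sec:prelim}

This section fixes conventions and collects the chromatic homotopy theory that we need. The prime $p$ is fixed until Section~\ref{sec:integral}.

\subsection{Conventions}

Spaces, maps, and mapping spaces are pointed, and cohomology is reduced, so that $E^0(A)=[A,\Oi E]$. We usually omit $\Si$. We write $F(-,-)$ for function spectra, $D$ for Spanier--Whitehead duality, and $\bS_p$ for the $p$-complete sphere. Equations between maps hold in the homotopy category. A spectrum is \emph{simply connected} if its homotopy groups vanish in degrees at most $1$.

\begin{defn}
A \emph{finite $p$-complete spectrum} is the $p$-completion of a finite spectrum.
\end{defn}

These are exactly the bounded below $p$-complete spectra with finite total mod $p$ homology, as one sees from a homology decomposition, whose attaching maps have finite order. In particular the class is closed under wedge summands. Their homotopy groups are finitely generated $\bZ_p$-modules. We will use without comment that an additive map between finitely generated $\bZ_p$-modules is $\bZ_p$-linear.

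\subsection{Telescopic functors}\label{sec:tel}

\begin{defn}
A \emph{periodic complex of height $t\ge1$} is a pair $(V,v)$ in which
\begin{itemize}
\item $V$ is a finite complex of type $t$ which is a triple suspension and whose reduced integral homology is a finite $p$-group, and
\item $v\colon\Sigma^dV\to V$, with $d>0$, is a map of spaces which stabilizes to a $v_t$-self map.
\end{itemize}
\end{defn}

These exist at every height by the periodicity theorem \cite{HS98}. For a space $Y$ we write $\pi_k(Y;V)=[\Sigma^kV,Y]$.

\begin{construction}[{see \cite[\S3]{Kuh08}}]\label{con:phi}
Let $(V,v)$ be a periodic complex. Precomposition with $v$ defines the homotopy colimits
\[
\Phi_vY=\colim_N\,\Sigma^{-Nd}\Si\Map(V,Y),
\qquad
T_v=\colim_N\,\Sigma^{-Nd}DV.
\]
Then $\pi_k\Phi_vY=\colim_N\pi_{k+Nd}(Y;V)$. For a spectrum $E$, let
\[
j_N\colon F(V,E)\to\Sigma^{Nd}E\wedge T_v
\]
be the canonical map. The counit $\Si\Oi F(V,E)\to F(V,E)$ commutes with precomposition by $v$, so it induces a map $\Phi_v\Oi E\to E\wedge T_v$. This map is an isomorphism on homotopy groups, and we use it as an identification.
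\end{construction}

Thus a map of spaces $\varphi\colon\Oi E\to\Oi E'$ induces a map of spectra $\Phi_v\varphi\colon E\wedge T_v\to E'\wedge T_v$, and $\Phi_v(\Oi\ell)=\ell\wedge T_v$ when $\ell$ is a map of spectra.

\begin{lem}\label{lem:jN}
Let $B$ be a space, and regard $x\in E^0(B\wedge V)$ as a map $B\to F(V,E)$. Then
\[
j_N(\varphi_*x)=\Sigma^{Nd}\Phi_v\varphi\circ j_N(x).
\]
\end{lem}
\begin{proof}
Under our identification, $j_N(x)$ is the composite $\Si B\to\Si\Map(V,\Oi E)\to\Sigma^{Nd}\Phi_v\Oi E$. The second map is natural in the space $\Oi E$.
\end{proof}

We quote three further facts.

\begin{thm}\label{thm:quoted}\
\begin{enumerate}
\item \cite[Lemma 3.1]{Kuh08} For a finite complex $A$ we have $\Phi_v\Map(A,Y)\simeq F(A,\Phi_vY)$.
\item \cite[Theorem 1.1]{Kuh08} There is a functor $\Phi_1$ from spaces to $K(1)$-local spectra with natural equivalences $\Phi_1\Oi E\simeq L_{K(1)}E$ and $F(V,\Phi_1Y)\simeq\Phi_vY$ for $(V,v)$ of height $1$.
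\item \cite{Bou01}, \cite[Proposition 2.11, Remark 2.12]{LMMT24} Let $n\ge1$, and let $Y$ be an $n$-connected space with $p$-primary torsion homotopy groups. If $\Phi_vY\simeq0$ for all periodic complexes of height at most $n$, then $Y$ is $K(i)$-acyclic for $0\le i\le n$.
\end{enumerate}
\end{thm}

In (2) we have used the theorem of Mahowald and Miller that $L_{T(1)}=L_{K(1)}$.

\subsection{Two consequences of the nilpotence theorem}

\begin{lem}\label{lem:nilp}
Let $(V,v)$ have height $t$. A $K(t)_*$-isomorphism between objects of the thick subcategory generated by $T_v$ is an equivalence.
\end{lem}
\begin{proof}
We have $T_v\simeq L_t^fDV$, where $L_t^f$ is the finite localization. Hence the cofiber $M$ of the given map is a dualizable $L_t^f\bS$-module. It is $K(i)$-acyclic for every $0\le i\le\infty$, because $T_v$ is so for $i\ne t$. The same is then true of the ring spectrum $F(M,M)\simeq F(M,L^f_t\bS)\wedge M$. By \cite[Theorem 3]{HS98} the unit of this ring is nilpotent, so $M\simeq0$.
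\end{proof}

Note that this thick subcategory contains $X\wedge T_v$ for every finite $p$-complete $X$. The second consequence is a rate for chromatic convergence. As usual, $L_n$ is localization at $K(0)\vee\dots\vee K(n)$.

\begin{lem}\label{lem:rate}
Let $U$ be a finite $p$-local spectrum. Then $\pi_kU\to\pi_kL_{k-1}U$ is injective for all sufficiently large $k$.
\end{lem}
\begin{proof}
Let $J_n$ be the fiber of $\bS_{(p)}\to L_n\bS$, and put $J_{-1}=\bS_{(p)}$. The functor $L_n$ is smashing, and each map $J_n\to J_{n-1}$ is zero on $BP_*$ \cite[\S\S7.5, 8.6]{Rav92}. Suppose that $U$ has $c$ cells. By induction on $c$, a composite of $c$ consecutive maps $U\wedge J_n\to U\wedge J_{n-1}$ is zero on $BP_*$.

A map $h$ which is zero on $BP_*$ raises the Adams--Novikov filtration of homotopy classes. Indeed, if $I$ is the fiber of $\bS_{(p)}\to BP$, then $BP_*(I^{\wedge s})$ is free, so $I^{\wedge s}\wedge h$ is also zero on $BP_*$. Any homotopy class in its image therefore lifts one more stage up the Adams tower.

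The kernel in question is the image of $\pi_k(U\wedge J_{k-1})$, so it consists of classes of filtration at least $\lfloor k/c\rfloor$. On the other hand, Hopkins and Smith showed that there is a function $f(k)=o(k)$ such that, in any connective $p$-local spectrum, every class of degree less than $k$ and Adams--Novikov filtration at least $f(k)$ is zero \cite[Theorem 3.30]{Mat17}. Applying this to a suspension of $U$ finishes the proof.
\end{proof}

\section{Cohomotopy of finite abelian groups}\label{sec:segal}

In this section $C$ is a finite abelian $p$-group, and we regard $BC$ as a topological abelian group. We define the free orbit count in Section~\ref{sec:orb}. We then give two descriptions of it, one using Morava $K$-theory in Section~\ref{sec:count} and one using a torus in Section~\ref{sec:torus}.

\subsection{The free orbit count}\label{sec:orb}

\begin{notn}\label{notn:tr}
Let $\varepsilon\colon BC_+\to\bS$ be the augmentation, and let $\tr_C\colon BC_+\to\bS$ be the transfer of the universal cover. For a subgroup $H\le C$, let $b_H$ be the composite
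\[
B(C/H)_+\wedge BC_+\longrightarrow B(C/H)_+\xrightarrow{\ \tr_{C/H}\ }\bS,
\]
where the first map is induced by addition. For any spectrum $M$, the maps $1\wedge b_H$ and $1\wedge\tr_C$ have adjoints
\[
\nu_H\colon M\wedge B(C/H)_+\to F(BC_+,M),
\qquad
\tr\colon M\to F(BC_+,M).
\]
These are natural in $M$, and $\tr$ is the restriction of $\nu_0$ to the basepoint of $BC$.
\end{notn}

Up to inversion in $C/H$, the map $\nu_H$ is the norm for $C/H$ followed by inflation. Carlsson's theorem \cite{Car84} and the Segal--tom Dieck splitting (see \cite{LMM82}) therefore give the following for $X=\bS_p$. The general case follows by smashing with a finite spectrum.

\begin{thm}[Segal conjecture]\label{thm:segal}
For a finite $p$-complete spectrum $X$, the maps $\nu_H$ give an equivalence
\[
\bigvee_{H\le C}X\wedge B(C/H)_+\xrightarrow{\ \simeq\ }F(BC_+,X).
\]
In particular $\pi_0F(BC_+,\bS_p)$ is the $p$-completed Burnside ring of $C$.
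\end{thm}

\begin{defn}\label{defn:orb}
Let $q\colon F(BC_+,X)\to X\wedge BC_+$ be the projection onto the summand with $H=0$. The \emph{free orbit count} is the map
\[
\orb=(1\wedge\varepsilon)\circ q\colon F(BC_+,X)\to X.
\]
\end{defn}

The next lemma is where simple connectivity enters.

\begin{lem}\label{lem:conn}
Let $X$ be a simply connected finite $p$-complete spectrum.
\begin{enumerate}
\item $X^0\big((B\bZ/p)^{\wedge m}\big)=0$ for all $m\ge1$.
\item $X^{-1}(\CP^\infty)=X^{-2}(\CP^\infty)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem~\ref{thm:segal} the spectrum $F(BC_+,X)$ is simply connected. Since $(B\bZ/p)^{\wedge m}$ is a stable summand of $B(\bZ/p)^m_+$, this proves (1).

The spectrum $X$ is built from finitely many $\Sigma^k\bS_p$ with $k\ge2$. So for (2) it suffices to show that $\pi_sF(\CP^\infty,\bS_p)=0$ for $s\le0$. Let $\mu_k\subset S^1$ be the subgroup of order $p^k$. The map $\colim_kB\mu_k\to\CP^\infty$ is a mod $p$ homology equivalence. The groups $\pi_sF(B\mu_k,\bS_p)$ are finitely generated $\bZ_p$-modules, so there are no $\lim^1$ terms and
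\[
\pi_sF(\CP^\infty,\bS_p)=\lim_k\pi_sF(B\mu_k,\bS_p).
\]
For $s<0$ the terms are zero. For $s=0$ they are the augmentation ideals of the completed Burnside rings, spanned by the elements $[\mu_k/H]-|\mu_k/H|$ with $H$ proper. Such an element restricts to $p\,([\mu_{k-1}/H]-|\mu_{k-1}/H|)$. The transition maps are therefore divisible by $p$, and the limit is zero.
\end{proof}

\subsection{Counting orbits in Morava $K$-theory}\label{sec:count}

Let $\LT$ be a Lubin--Tate spectrum of height $t$, and let $K=\LT/(p,u_1,\dots,u_{t-1})$. This is a ring spectrum which is a wedge of suspensions of $K(t)$. We write $\kappa\colon M\to K\wedge M$ for the map induced by its unit.

\begin{prop}\label{prop:ev}
Let $t\ge2$. There is a map $\ev\colon F(BC_+,M)\to K\wedge M$, natural in the spectrum $M$, such that
\begin{enumerate}
\item $\ev\circ\tr=\kappa$ for every $M$, and
\item $\ev=\kappa\circ\orb$ when $M$ is a finite $p$-complete spectrum.
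\end{enumerate}
\end{prop}
\begin{proof}
For a finite abelian $p$-group $G$, the module $\LT^*(BG_+)$ is free on finitely many generators of even degree. Hence the K\"unneth formula holds for these groups, and $\pi_0L_{K(t)}(\LT\wedge BG_+)$ is the $\LT^0$-linear dual of $\LT^0(BG_+)$. The norm $L_{K(t)}(\LT\wedge BC_+)\to F(BC_+,\LT)$ is an equivalence \cite{GS96,Str00}. So there is a unique linear map $I\colon\LT^0(BC_+)\to\LT^0$ with $(1\otimes I)(b_0)=1$.

By \cite{HKR00} there is a rational extension $R$ of $\LT^0$ such that $R\otimes_{\LT^0}\LT^0(BG_+)$ is naturally the ring of $R$-valued functions on $\Hom(\bZ_p^t,G)$. The class $\tr_G$ corresponds to the function with value $|G|$ at $0$ and value zero elsewhere. Thus $b_H$ corresponds to the function
\[
(\beta,\alpha)\longmapsto
\begin{cases}
|C/H| & \text{if $\beta+\alpha=0$ in $\Hom(\bZ_p^t,C/H)$,}\\
0 & \text{otherwise.}
\end{cases}
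\]
Taking $H=0$ shows that $I(f)=|C|^{-1}\sum_\alpha f(\alpha)$. For general $H$, each $-\beta$ has exactly $|H|^t$ lifts $\alpha$, so
\begin{equation}\label{eq:weight}
(1\otimes I)(b_H)=|C|^{-1}\,|C/H|\,|H|^t=|H|^{t-1}.
\end{equation}
This equation holds in $\LT^0(B(C/H)_+)$, since that module is free.

Let $e\in\pi_0(K\wedge BC_+)$ be the image of $I$, and define $\ev$ to be the composite
\[
F(BC_+,M)\xrightarrow{\ e\wedge1\ }K\wedge BC_+\wedge F(BC_+,M)\longrightarrow K\wedge M.
\]
By \eqref{eq:weight} we have $\ev\circ\nu_H=|H|^{t-1}\,\kappa\circ(1\wedge\varepsilon)$. The case $H=0$ gives (1). Since $t\ge2$ and $p=0$ in $\pi_0K$, the composite is zero for $H\ne0$. Theorem~\ref{thm:segal} now gives (2).
\end{proof}

\subsection{Counting orbits with a torus}\label{sec:torus}

Let $\bT=B\bZ^m$ be the torus of dimension $m\ge1$. If $\bT$ acts on an unpointed space $Y$, then a stable class $z\in\pi_m(\bT_+)$ gives a stable map $z_Y\colon\Sigma^mY_+\to Y_+$, natural in $Y$.

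\begin{lem}\label{lem:torus}
There are stable maps $z\colon S^m\to\bT_+$ and $c\colon\bT_+\to S^m$ with the following properties.
\begin{enumerate}
\item $c\circ z_{\bT}=\Sigma^m\varepsilon$.
\item For every $\bT$-space $Y$ and every triple suspension $A$, the stable map $1\wedge z_Y\colon\Sigma^mA\wedge Y_+\to A\wedge Y_+$ is induced by a map of spaces.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $m=1$, and let $c\colon S^1_+\to S^1$ be the collapse map. The composite of $c$ with multiplication is adjoint to a map $\Si S^1_+\to F(S^1_+,\Sigma\bS)$. This is a homology isomorphism, hence an equivalence. Let $z$ be the preimage of $\Sigma\varepsilon$, so that (1) holds. The group $\pi_4$ of the space $\Sigma^3(S^1_+)\simeq S^3\vee S^4$ is already stable, so $z$ is represented by a map of spaces $S^4\to\Sigma^3(S^1_+)$. This proves (2).

In general take $m$-fold smash powers, changing the sign of $c$ if necessary. Then (1) is immediate. Property (2) holds because $z_Y$ is the composite of the operators for the $m$ coordinate circles.
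\end{proof}

A homomorphism $\bZ^m\to C$ makes $\bT$ act by translation on $BC$ and on each $B(C/H)$. For any spectrum $M$, precomposition with $z_{BC}$ then gives a map
\[
\delta\colon\Sigma^mF(BC_+,M)\to F(BC_+,M).
\]

\begin{prop}\label{prop:rho}
Let $X$ be a finite $p$-complete spectrum, and let $\gamma\colon X\to P$ be a map to a spectrum for which $\bigoplus_k\pi_kP$ is a finite $p$-group. For every $m\ge1$ there are a quotient $C=(\bZ/p^k)^m$ of $\bZ^m$ and a map $\rho\colon F(BC_+,X)\to\Sigma^mP$ such that
\[
\rho\circ\delta=\Sigma^m(\gamma\circ\orb).
\]
\end{prop}
\begin{proof}
Put $C_k=(\bZ/p^k)^m$. The projections give $\bT$-equivariant maps $\bT\to BC_{k+1}\to BC_k$, and these induce an isomorphism $\colim_kH^*(BC_k;\bF_p)\cong H^*(\bT;\bF_p)$. Since $P$ is a finite extension of suspensions of $H\bF_p$, we obtain
\[
\colim_kP^*(X\wedge BC_{k+})\cong P^*(X\wedge\bT_+).
\]
By surjectivity, for some $k$ there is a map $\rho'\colon X\wedge BC_{k+}\to\Sigma^mP$ which restricts to $\gamma\wedge c$ on $X\wedge\bT_+$. By Lemma~\ref{lem:torus}(1), the equation
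\begin{equation}\label{eq:rho}
\rho'\circ(1\wedge z_{BC_k})=\Sigma^m(\gamma\wedge\varepsilon)
\end{equation}
holds after restriction to $\bT$. By injectivity it holds on $BC_k$ itself once we increase $k$ and pull back $\rho'$. Fix such a $k$, and set $C=C_k$ and $\rho=\rho'\circ q$.

The addition map $B(C/H)\times BC\to B(C/H)$ gives the same result whether $\bT$ acts on the first factor or the second. Hence
\[
\delta\circ\Sigma^m\nu_H=\nu_H\circ(1\wedge z_{B(C/H)})
\]
for every $H$. Thus $\delta$ respects the splitting of Theorem~\ref{thm:segal}, and $q\circ\delta=(1\wedge z_{BC})\circ\Sigma^mq$. Combining this with \eqref{eq:rho} proves the claim.
\end{proof}

\section{Linearization}\label{sec:lin}

In this section we prove Theorem~\ref{thm:lin}, and $E$, $X$, and $\varphi$ are as in its statement. We construct $\ell$ in Section~\ref{sec:constr}, first on finite quotients of $X$ and then in the limit. In Section~\ref{sec:compare} we compare $\ell$ with the telescopic functors.

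\subsection{Construction of the linearization}\label{sec:constr}

\begin{defn}\label{defn:fC}
For a finite abelian $p$-group $C$ and a space $A$, let $\varphi_C$ be the composite function
\[
E^0(A)\xrightarrow{\ \tr\ }E^0(A\wedge BC_+)\xrightarrow{\ \varphi_*\ }X^0(A\wedge BC_+)\xrightarrow{\ \orb\ }X^0(A).
\]
\end{defn}

\begin{notn}\label{notn:Pn}
For $n\ge1$ let $P_n=\tau_{\le n}(X/p^n)$, with its canonical map $\gamma_n\colon X\to P_n$. Then $\bigoplus_k\pi_kP_n$ is a finite $p$-group, and $X$ is the homotopy limit of the tower $\{P_n\}$.
\end{notn}

\begin{prop}\label{prop:stage}
For each $n$ there are a finite abelian $p$-group $C$ and a map of spectra $\ell_n\colon E\to P_n$ such that
\[
\ell_n\circ x=\gamma_n\circ\varphi_C(x)
\]
for every triple suspension $A$ and every $x\in E^0(A)$.
\end{prop}
\begin{proof}
Put $m=n+2$, and choose $C$ and $\rho$ by applying Proposition~\ref{prop:rho} to $\gamma_n$. Consider the map of spaces
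\[
\Oi\Sigma^mE\xrightarrow{\ \Oi(\delta\circ\Sigma^m\tr)\ }\Map(BC_+,\Oi E)\xrightarrow{\ \varphi_*\ }\Map(BC_+,\Oi X)\xrightarrow{\ \Oi\rho\ }\Oi\Sigma^mP_n.
\]
Since $\Sigma^mE$ is $(m-1)$-connected, the fiber of the counit $\Si\Oi\Sigma^mE\to\Sigma^mE$ is $(2m-1)$-connected. The spectrum $\Sigma^mP_n$ has no homotopy above degree $2m-2$. The displayed composite is therefore $\Oi\Sigma^m\ell_n$ for a map of spectra $\ell_n\colon E\to P_n$.

Evaluating on $\Sigma^mx\colon\Sigma^mA\to\Oi\Sigma^mE$ gives
\[
\Sigma^m(\ell_n\circ x)=\rho\big(\varphi_*(\delta\tr x)\big).
\]
For every spectrum $M$, the operation $\delta\colon M^0(A\wedge BC_+)\to M^0(\Sigma^mA\wedge BC_+)$ is precomposition with the map of spaces provided by Lemma~\ref{lem:torus}(2). It therefore commutes with $\varphi_*$, which is postcomposition. Hence
\[
\Sigma^m(\ell_n\circ x)=\rho\,\delta(\varphi_*\tr x)=\Sigma^m\big(\gamma_n\circ\orb(\varphi_*\tr x)\big)
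\]
by Proposition~\ref{prop:rho}, and this is the claim.
\end{proof}

\begin{cor}\label{cor:limit}
There is a map of spectra $\ell\colon E\to X$ with the following property. For every finite triple suspension $A$ whose reduced homology is a finite $p$-group, there is a finite abelian $p$-group $C$ such that $\ell\circ x=\varphi_C(x)$ for all $x\in E^0(A)$.
\end{cor}
\begin{proof}
The groups $P_s^k(E)$ are finite by our hypothesis on $E$, so $[E,X]=\lim_s[E,P_s]$. Let $S_s\subset[E,P_s]$ be the set of images of the maps $\ell_n$ with $n\ge s$. The $S_s$ form a tower of nonempty finite sets, and we choose $\ell$ in its limit.

For $A$ as in the statement, the group $X^0(A)=\lim_sP_s^0(A)$ is finite, so it injects into $P_s^0(A)$ for some $s$. Choose $n\ge s$ such that $\ell_n$ maps to $\gamma_s\circ\ell$. The group $C$ belonging to $\ell_n$ has the required property.
\end{proof}

\subsection{Comparison with the telescopic functors}\label{sec:compare}

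\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Let $\ell$ be as in Corollary~\ref{cor:limit}, let $(V,v)$ have height $t\ge2$, and let $K$ be as in Section~\ref{sec:count}. We will show that
\begin{equation}\label{eq:goal}
\kappa\circ(\ell\wedge T_v)\circ u=\kappa\circ\Phi_v\varphi\circ u
\end{equation}
for every map $u\colon U\to E\wedge T_v$ from a finite spectrum. This suffices. Indeed, $K$ is a ring spectrum, so $\kappa\circ h$ determines $K_*h$ for any map $h$, and $K_*(E\wedge T_v)$ is the union of the images of the maps $K_*u$.

For large $N$ we have $\Sigma^{Nd}U=\Si B$ for a finite complex $B$, and $\Sigma^{Nd}u=j_N(x)$ for some $x\in E^0(B\wedge V)$. From now on we suppress $\Sigma^{Nd}$. Apply Corollary~\ref{cor:limit} to $A=B\wedge V$ to obtain a group $C$, and put
\[
y=\varphi_*(\tr x)\in X^0(B\wedge BC_+\wedge V).
\]
We regard $y$ as a map $B\to F(BC_+,F(V,X))$. The spectrum $F(V,X)$ is finite and $p$-complete, and $\ell\circ x=\orb(y)$. Lemma~\ref{lem:jN} for the space $B\wedge BC_+$, together with the naturality of $\tr$, gives
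\begin{equation}\label{eq:jy}
j_N(y)=\Phi_v\varphi\circ j_N(\tr x)=\tr(\Phi_v\varphi\circ u).
\end{equation}
We now compute:
\begin{align*}
\kappa\circ(\ell\wedge T_v)\circ u
&=(K\wedge j_N)\circ\kappa\circ\orb(y) && \text{since $\ell\circ x=\orb(y)$,}\\
&=(K\wedge j_N)\circ\ev(y) && \text{by Proposition~\ref{prop:ev}(2),}\\
&=\ev(j_N(y)) && \text{by naturality of $\ev$,}\\
&=\ev\big(\tr(\Phi_v\varphi\circ u)\big) && \text{by \eqref{eq:jy},}\\
&=\kappa\circ\Phi_v\varphi\circ u && \text{by Proposition~\ref{prop:ev}(1).}
\end{align*}
This proves \eqref{eq:goal}.
\end{proof}

\section{Retracts of the zeroth space}\label{sec:retracts}

Linearization gives no control at heights zero and one, or over a bounded range of homotopy groups. In this section we show that no such control is needed. Throughout, $X$ is a simply connected finite $p$-complete spectrum, $Z=\Oi X$, and $Y$ is a retract of $Z$ by means of maps
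\[
Y\xrightarrow{\ i\ }Z\xrightarrow{\ r\ }Y,\qquad ri=1.
\]
Then $Y$ is simply connected, and its homotopy groups are finitely generated $\bZ_p$-modules.

\subsection{Retracts of low height}

\begin{defn}
The retract $Y$ has \emph{low height} if $\Phi_vY\simeq0$ for every periodic complex of height at least $2$.
\end{defn}

\begin{thm}\label{thm:low}
A retract of $Z$ of low height is contractible.
\end{thm}

We prepare for the proof with three lemmas. Fix a periodic complex $(M,\alpha)$ of height $1$ in which $M$ is a mod $p$ Moore space and $\alpha\colon\Sigma^dM\to M$ is an Adams map.

\begin{lem}\label{lem:periodic}
If $Y$ has low height, then $\alpha^*\colon\pi_k(Y;M)\to\pi_{k+d}(Y;M)$ is bijective for all large $k$.
\end{lem}
\begin{proof}
Let $A$ be the cofiber of $\alpha$, a finite complex of type $2$. We must show that $\pi_k\Map(A,Y)=0$ for large $k$. The space $\Map(A,Y)$ is a retract of $\Oi U$, where $U=F(A,X)$ is a finite $p$-torsion spectrum. For any periodic complex $(V,v)$ we have $\Phi_v\Map(A,Y)\simeq F(A,\Phi_vY)$. At heights at least $2$ this vanishes by hypothesis. At height $1$ it is a retract of $DA\wedge X\wedge T_v$, which vanishes because $A$ has type $2$.

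Let $k\ge2$. By Theorem~\ref{thm:quoted}(3), the $(k-1)$-connected cover of $\Map(A,Y)$ is $K(n)$-acyclic for $0\le n\le k-1$. Every map from this cover to $\Oi L_{k-1}U$ is therefore null. It follows that the summand $\pi_k\Map(A,Y)$ of $\pi_kU$ maps to zero in $\pi_kL_{k-1}U$. Now apply Lemma~\ref{lem:rate}.
\end{proof}

The next lemma rests on the form of the $K$-localization of $\CP^\infty$ (compare \cite[\S9]{Rav84}).

\begin{lem}\label{lem:CP}
Let $L$ be a $K(1)$-local spectrum. If $L^{-1}(\CP^\infty_+)$ and $L^{-2}(\CP^\infty_+)$ are finitely generated $\bZ_p$-modules, then $L\simeq0$.
\end{lem}
\begin{proof}
Let $\xi\colon\CP^\infty_+\to KU$ classify the tautological line bundle, and let $[p]$ be the $p$th power map of $\CP^\infty$. The mod $p$ $K$-homology groups of $\CP^\infty_+$ and of $KU$ are concentrated in even degrees. In degree zero they are the continuous $\bF_p$-valued functions on $\bZ_p$ and on $\bZ_p^\times$, respectively. Here the value at $a$ is the pairing with $\xi^a$, respectively with the Adams operation $\psi^a$ (see \cite{AHS71}). Therefore
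\[
(\xi,[p])\colon\Si\CP^\infty_+\longrightarrow KU\vee\Si\CP^\infty_+
\]
sends a function $f$ to the pair consisting of $f|_{\bZ_p^\times}$ and $a\mapsto f(pa)$. This is a bijection, so the map is a $K(1)$-equivalence, and
\[
L^{-s}(\CP^\infty_+)\cong L^{-s}(KU)\oplus L^{-s}(\CP^\infty_+).
\]
Finite generation forces $L^{-s}(KU)=0$ for $s=1,2$, so $F(KU,L)\simeq0$ by Bott periodicity. Since $KU\simeq KO/\eta$ and $\eta$ is nilpotent, $F(KO,L)\simeq0$ as well. Finally, $L_{K(1)}\bS$ is the fiber of a self-map of $L_{K(1)}KO$, so $L\simeq F(L_{K(1)}\bS,L)\simeq0$.
\end{proof}

\begin{lem}\label{lem:truncated}
If $Y$ has low height, then $\pi_kY=0$ for all large $k$.
\end{lem}
\begin{proof}
Let $L=\Phi_1Y$. This is a retract of $\Phi_1Z\simeq L_{K(1)}X$, so its homotopy groups are finitely generated $\bZ_p$-modules. Let $\psi$ be the composite
\[
Y\xrightarrow{\ i\ }\Oi X\longrightarrow\Oi L_{K(1)}X\xrightarrow{\ \Oi\Phi_1r\ }\Oi L.
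\]
By the naturality in Theorem~\ref{thm:quoted}(2), the map $\Phi_1\psi$ is identified with $\Phi_1r\circ\Phi_1i=1$. Hence $\Phi_\alpha\psi$ is an equivalence. In high degrees $\alpha$ acts bijectively on $\pi_*(Y;M)$ by Lemma~\ref{lem:periodic}, and on $\pi_*(\Oi L;M)$ because $L$ is $K(1)$-local. So $\psi$ is an isomorphism on $\pi_k(-;M)$ for large $k$.

Let $G$ be the basepoint component of the fiber of $\psi$. For large $k$ the group $\pi_kG$ is $p$-divisible. It is also an extension of finitely generated $\bZ_p$-modules, so it is zero. Choose $m\ge1$ such that $\pi_kG=0$ for $k>m$. For $s=1,2$ we have an exact sequence
\[
\pi_s\Map(\CP^\infty,Y)\longrightarrow L^{-s}(\CP^\infty)\xrightarrow{\ \partial\ }\pi_{s-1}\Map(\CP^\infty,G).
\]
The first group is a retract of $X^{-s}(\CP^\infty)$, so it vanishes by Lemma~\ref{lem:conn}(2). Thus $\partial$ has trivial kernel. The restriction $\Map(\CP^\infty,G)\to\Map(\CP^m,G)$ is an equivalence by the choice of $m$. By naturality of $\partial$, the restriction $L^{-s}(\CP^\infty)\to L^{-s}(\CP^m)$ is injective.

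It follows that $L^{-s}(\CP^\infty_+)=\pi_sL\oplus L^{-s}(\CP^\infty)$ is finitely generated for $s=1,2$. Lemma~\ref{lem:CP} gives $L\simeq0$, and so $Y\simeq G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Suppose that $Y$ is not contractible. By Lemma~\ref{lem:truncated} it has a top nonzero homotopy group $\pi=\pi_mY$, and $m\ge2$. Let $W=(B\bZ/p)^{\wedge(m-1)}$, and consider the exact sequence of pointed sets
\[
[\Sigma W,\tau_{\le m-1}Y]\longrightarrow H^m(W;\pi)\longrightarrow[W,Y].
\]
The first set is trivial because $\Sigma W$ is $(m-1)$-connected. The last is trivial by Lemma~\ref{lem:conn}(1). But $H^m(W;\pi)$ contains $\operatorname{Ext}(H_{m-1}W,\pi)=\pi/p$, which is nonzero since $\pi$ is a nonzero finitely generated $\bZ_p$-module. This is a contradiction.
\end{proof}

\subsection{A Whitehead theorem}

We pass from retracts to self-maps using limits of iterates, as in \cite{AK89}. The result may be compared with the theorem of Barthel, Heuts, and Meier \cite{BHM21}, which concerns finite complexes and uses all heights.

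\begin{thm}\label{thm:whitehead}
Let $Y$ be a retract of $Z$, and let $g\colon Y\to Y$ be a map such that $\Phi_vg$ is an equivalence for every periodic complex of height at least $2$. Then $g$ is an equivalence.
\end{thm}
\begin{proof}
For a finite suspension $A$, the group $[A,Y]$ is a finitely generated $\bZ_p$-module on which $g$ acts linearly. By Fitting's lemma it splits as $N(A)\oplus I(A)$, where $g$ is topologically nilpotent on $N(A)$ and invertible on $I(A)$. The powers $g^{n!}$ converge to the projection onto $I(A)$.

The mod $p$ homology of $Z$ is finite in each degree. With $P_n$ as in Notation~\ref{notn:Pn}, it follows that $[Z,Z]=X^0(Z)=\lim_nP_n^0(Z)$ is a profinite group. Restriction along a map $A\to Z$ is continuous. Let $g_\infty$ be the limit of a convergent subsequence of the maps $ig^{n!}r$, and put $h=ir-g_\infty\in X^0(Z)$. For each finite suspension $A$, the map $h$ acts on $[A,Z]$ as an idempotent with image $i_*N(A)$.

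Let $Y_0$ and $Y_1$ be the mapping telescopes of $h$ and $1-h$. The map $Z\to Y_0\times Y_1$ is an isomorphism on homotopy groups, so $Y_0$ is a retract of $Z$. Moreover the composite $Y\to Z\to Y_0$ carries $N(A)$ isomorphically onto $[A,Y_0]$.

Let $(V,v)$ have height at least $2$. The group $N(\Sigma^kV)$ is finite, so it is annihilated by a power of $g$. Since $\Phi_vg$ is an equivalence, $N(\Sigma^kV)$ maps to zero in $\pi_k\Phi_vY$. Hence every element of $\pi_k(Y_0;V)$ is annihilated by a power of $v$, and $\Phi_vY_0\simeq0$. Thus $Y_0$ has low height, and it is contractible by Theorem~\ref{thm:low}. Therefore $N(S^k)=0$ for all $k\ge1$, which says that $g$ is an isomorphism on homotopy groups.
\end{proof}

Each $\Phi_vY$ is a retract of $X\wedge T_v$, so Lemma~\ref{lem:nilp} gives the form of this theorem that we will use.

\begin{cor}\label{cor:whitehead}
Let $g$ be a self-map of a retract of $Z$. If $K(t)_*\Phi_vg$ is an isomorphism for every $t\ge2$ and every periodic complex of height $t$, then $g$ is an equivalence.
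\end{cor}

\section{Uniqueness of infinite loop structures}\label{sec:unique}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:complete} and deduce Theorem~\ref{thm:integral} in Section~\ref{sec:integral}. The last two subsections give applications and show that the hypotheses are needed.

\subsection{The complete case}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (1), let $\varphi\colon\Oi E\to\Oi X$ be an equivalence, which we may take to be pointed. The homotopy groups of $E$ are finitely generated $\bZ_p$-modules, so its mod $p$ homology is finite in each degree. Let $\ell\colon E\to X$ be a linearization of $\varphi$, and put $g=\Oi\ell\circ\varphi^{-1}$. By Theorem~\ref{thm:lin}, $K(t)_*\Phi_vg$ is the identity at all heights $t\ge2$. By Corollary~\ref{cor:whitehead}, $g$ is an equivalence. Hence $\Oi\ell$ is an equivalence, and so is $\ell$ because $E$ and $X$ are connective.

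For (2), let $i\colon Y\to\Oi X$ and $r\colon\Oi X\to Y$ satisfy $ri=1$. Let $\ell\colon X\to X$ be a linearization of $ir$. The ring $[X,X]$ is a finitely generated $\bZ_p$-module, so the powers $\ell^{n!}$ converge to an idempotent $e$. Split it as $e=ab$, with maps $a\colon X'\to X$ and $b\colon X\to X'$ satisfying $ba=1$.

Let $(V,v)$ have height $t\ge2$. The action of $[X,X]$ on $K(t)_*(X\wedge T_v)$ factors through the finite ring $[X,X]/p$. The map $\ell$ acts as the idempotent $K(t)_*\Phi_v(ir)$, so $e$ acts in the same way. Now consider
\[
f=\Oi b\circ i\colon Y\to\Oi X',\qquad f'=r\circ\Oi a\colon\Oi X'\to Y.
\]
The functor $K(t)_*\Phi_v$ does not distinguish $\Oi e$ from $ir$. So it sends $f'f=r\circ\Oi e\circ i$ and $ff'=\Oi b\circ ir\circ\Oi a$ to identity maps. By Corollary~\ref{cor:whitehead} both composites are equivalences, and therefore so is $f$.
\end{proof}

Since $X'$ is again a simply connected finite $p$-complete spectrum, the two parts combine as follows.

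\begin{cor}
Let $X$ be a simply connected finite $p$-complete spectrum and let $E$ be connective. Then the space $\Oi E$ is a retract of $\Oi X$ if and only if the spectrum $E$ is a retract of $X$. In particular, $\Oi X$ is a product of two noncontractible spaces if and only if $X$ is a wedge of two nonzero spectra.
\end{cor}

\subsection{The integral case}\label{sec:integral}

For suspensions we use a standard argument with homology primitives (compare \cite[\S2]{Kuh15}). In this subsection $H_*$ is reduced mod $p$ homology. At $p=2$, read $Sq^i_*$ for $P^i_*$ and omit the classes $\beta Q^sy$.

\begin{lem}\label{lem:nishida}
Let $W$ be a connected space, let $E$ be a finite spectrum, and let $\theta\colon H_*QW\to H_*E$ be induced by a stable map. Then $\theta(Q^sy)=\theta(\beta Q^sy)=0$ for all $s$ and all $y\in H_*QW$.
\end{lem}
\begin{proof}
We use induction on the degree of $y$. This degree is positive, so $Q^sy=0$ unless $s>0$. The Nishida relations \cite[I.1.1]{CLM76} give
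\[
P_*^{(p-1)s}Q^{ps}y=\pm Q^sy+\sum_{i>0}c_i\,Q^{s+i}P_*^iy
\]
for some $c_i\in\bF_p$. By induction $\theta$ kills the sum, so $\theta(Q^sy)=\pm P_*^{(p-1)s}\theta(Q^{ps}y)$. Iterating, $\theta(Q^sy)$ is a Steenrod operation applied to $\theta(Q^{p^ks}y)$ for every $k$. The latter is zero for large $k$ because $H_*E$ is bounded. Finally, $\theta$ commutes with $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
The spectrum $E$ is simply connected with finitely generated homotopy groups. Hence $\Oi(E^\wedge_p)$ is the $p$-completion of $\Oi E$, and Theorem~\ref{thm:main} gives $E^\wedge_p\simeq X^\wedge_p$ for every $p$. The finitely generated groups $H_k(E;\bZ)$ and $H_k(X;\bZ)$ are therefore isomorphic, and so $E$ is finite.

Now $[E^\wedge_p,X^\wedge_p]=[E,X]\otimes\bZ_p$. So an equivalence of completions is congruent modulo $p$ to a map $E\to X$. That map is a mod $p$ homology isomorphism, hence a $p$-local equivalence. If $X$ is rationally trivial, then $E$ and $X$ are the wedges of their $p$-localizations, and $E\simeq X$.

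Finally let $X=\Si W'$ with $W'=\Sigma W$, and let $\varphi\colon QW'\to\Oi E$ be an equivalence. Its restriction to $W'$ is adjoint to a map $h\colon X\to E$. We show that $h_*$ is surjective on mod $p$ homology for every $p$. Since the two sides have the same dimension, this will prove that $h$ is an equivalence.

The classes of $H_*W'\subset H_*QW'$ are primitive because $W'$ is a suspension. So the counit maps the primitives of $H_*\Oi X$ onto $H_*X$. The same holds for $E$, because $E^\wedge_p\simeq X^\wedge_p$. Since $\varphi_*$ is an isomorphism of coalgebras, the composite
\[
\theta\colon H_*QW'\xrightarrow{\ \varphi_*\ }H_*\Oi E\longrightarrow H_*E
\]
is surjective on primitives. By \cite[I.4]{CLM76}, the homology ring of $QW'$ is the free graded commutative algebra on a basis of $H_*W'$ and certain iterated Dyer--Lashof operations on it. These generators are primitive, so the primitives are spanned by the generators and their iterated $p$th powers. Thus they lie in the span of $H_*W'$ and classes of the form $Q^sy$ or $\beta Q^sy$. By Lemma~\ref{lem:nishida}, the restriction of $\theta$ to $H_*W'$ is surjective. This restriction is $h_*$.
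\end{proof}

\subsection{Applications}

We return to the question of the introduction. Write $N\cC$ for the nerve of a bicategory and $K\cC$ for the $K$-theory spectrum of a symmetric monoidal one. The $\Gamma$-object defining $K\cC$ is special, and its underlying space is $N\cC$ \cite[\S6]{GJO17}. So $\Oi K\cC\simeq N\cC$ when $N\cC$ is connected, and Theorem~\ref{thm:integral} gives the following.

\begin{cor}\label{cor:bicat}
Let $\cC$ be a symmetric monoidal bicategory such that $N\cC$ is simply connected and $K\cC$ is finite. Let $\cD$ be any symmetric monoidal bicategory with $N\cD\simeq N\cC$, for example $\cC$ with another symmetric monoidal structure. Then $K\cD$ is finite and $(K\cD)_{(p)}\simeq(K\cC)_{(p)}$ for every prime $p$.
\end{cor}

If $K\cC$ is rationally trivial or of the form $\Si\Sigma W$ with $W$ a connected finite complex, then $K\cD\simeq K\cC$. In that case \cite[Theorem 1.1]{GJO17} shows that permutative Gray-monoids representing $\cC$ and $\cD$ are joined by a zigzag of stable equivalences.

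A second application concerns spectra of units. It requires no divided powers and no condition on the multiplication.

\begin{cor}
Let $R\to\bS$ be an augmented $E_\infty$-ring spectrum whose augmentation ideal $I$ is a simply connected finite spectrum. Then the fiber of $\mathrm{gl}_1R\to\mathrm{gl}_1\bS$ is finite, and it is equivalent to $I$ at every prime.
\end{cor}
\begin{proof}
The fiber is connective, and its zeroth space is the translate $1+\Oi I$ of $\Oi I$. Apply Theorem~\ref{thm:integral}.
\end{proof}

\subsection{The hypotheses}\label{sec:sharp}

\begin{rmk}
Simple connectivity cannot be weakened to connectivity. The space $QS^1$ is the product of $S^1$ and its universal cover. So it is also the zeroth space of $\Sigma H\bZ\vee\tau_{\ge2}\Sigma\bS$, which is not equivalent to $\Sigma\bS$ at any prime.
\end{rmk}

\begin{rmk}
Finiteness cannot be weakened to finite type, even for suspension spectra. Let $F$ be the fiber of the map $\Si\CP^\infty\to\Sigma^2ku$ given by the reduced tautological line bundle. By Segal's splitting \cite{Seg73}, $Q\CP^\infty$ is also the zeroth space of $\Sigma^2ku\vee F$. The integral homology of this spectrum has torsion at every prime, while that of $\CP^\infty$ has none.
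\end{rmk}

\begin{rmk}
There is no fixed $m$ for which the theorem holds for $m$-fold deloopings and all larger ones. Choose any $m\ge1$ for which there is a nonzero class $\theta\in\pi_{m+1}\bS$, and let $Y$ be the fiber of the composite
\[
QS^{m+2}\times QS^{m+2}\longrightarrow QS^{m+2}\wedge QS^{m+2}\longrightarrow QS^{2m+4}\xrightarrow{\ \theta\ }QS^{m+3}.
\]
The first map becomes null after looping, so $\Omega^mY\simeq Q(S^2\vee S^2\vee S^2)$. But $\theta$ is a nonzero Whitehead product in $Y$, so $Y$ is not even an $H$-space.
\end{rmk}

\appendix
\section{Summary of the main constructions}\label{app}

For reference, we list the maps that enter the proof of Theorem~\ref{thm:main} and the places where the hypotheses are used.

\subsection{Maps}
\begin{itemize}
\item $\tr\colon M\to F(BC_+,M)$ is the transfer, defined for all spectra (Notation~\ref{notn:tr}).
\item $\orb\colon F(BC_+,X)\to X$ is the free orbit count, defined for finite $p$-complete spectra (Definition~\ref{defn:orb}).
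\item $\ev\colon F(BC_+,M)\to K\wedge M$ extends $\kappa\circ\orb$ to all spectra, at heights at least two (Proposition~\ref{prop:ev}).
\item $\delta\colon\Sigma^mF(BC_+,M)\to F(BC_+,M)$ is the torus operator. On triple suspensions it commutes with all maps of zeroth spaces (Section~\ref{sec:torus}).
\item $\varphi_C=\orb\circ\varphi_*\circ\tr$ approximates the linearization $\ell$ (Definition~\ref{defn:fC} and Corollary~\ref{cor:limit}).
\end{itemize}

\subsection{Hypotheses}
\begin{itemize}
\item Finiteness of $X$ is used for the Segal conjecture (Theorem~\ref{thm:segal}) and for the consequences of the nilpotence theorem (Lemmas~\ref{lem:nilp} and~\ref{lem:rate}).
\item Simple connectivity of $X$ enters through Lemma~\ref{lem:conn}. Part (2) excludes retracts of height one, and part (1) excludes finite Postnikov pieces.
\item The full infinite loop structure of $E$ is used in Proposition~\ref{prop:stage}, where the number of deloopings grows with $n$.
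\end{itemize}

\end{document}
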